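\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\newcommand\E{\operatorname{\mathbb{E}}}
\newcommand\Prob{\mathbb{P}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cK{\mathcal{K}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cS{\mathcal{S}}
\newcommand\cT{\mathcal{T}}
\newcommand\cU{\mathcal{U}}
\newcommand\bX{\mathbf{X}}
\newcommand\tv{d_{\mathrm{TV}}}
\newcommand\Ent{\operatorname{Ent}}
\newcommand\eps{\varepsilon}
\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}

\begin{document}

\title{A sharp rainbow embedding theorem for bounded degree graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
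Ehard, Glock and Joos proved in 2020 that every properly edge-coloured $K_n$ contains a rainbow copy of every bounded degree graph with at most $n$ vertices and at most $(1-o(1))n$ edges. Recently, Bowtell, Montgomery, M\"uyesser and Pokrovskiy reduced the error to a constant for paths and cycles.

In this paper, we determine the exact bound for the whole class. We prove that, for fixed $\Delta$ and sufficiently large $n$, every properly edge-coloured $K_n$ contains a rainbow copy of every graph with maximum degree at most $\Delta$, at most $n$ vertices and at most $n-4$ edges. The bound $n-4$ is best possible. In particular, a conjecture of Montgomery, Pokrovskiy and Sudakov holds for all bounded degree trees.
\end{abstract}

\maketitle

\section{Introduction}

An edge-colouring is \emph{proper} if each colour class is a matching, and a subgraph is \emph{rainbow} if no colour appears on it twice. In 1984, Maamoun and Meyniel~\cite{MaMe84} found proper edge-colourings of $K_n$ without a rainbow Hamilton path, and in 1989 Andersen~\cite{A89} conjectured that a rainbow path on $n-1$ vertices always exists. After approximate results of Alon, Pokrovskiy and Sudakov~\cite{APS17} and of Balogh and Molla~\cite{BM19}, the conjecture was proved for large $n$ by Bowtell, Montgomery, M\"uyesser and Pokrovskiy~\cite{Bo26}. Ara\'ujo, Liu, Martins, Mendon\c{c}a, Moreira, dos Santos and Yan~\cite{Ar26} showed that two rainbow cycles suffice to partition the vertex set, and asked what happens for powers of cycles.

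Behind these results lies a general question: which graphs have a rainbow copy in every properly edge-coloured $K_n$? There may be only $n-1$ colours, which limits the number of edges. Our main result says that for bounded degree graphs three spare colours overcome every other obstruction.

\begin{theorem}\label{thm:main}
For every $\Delta$ there is $n_0$ such that the following holds for all $n\geq n_0$. If $H$ is a graph with maximum degree at most $\Delta$, at most $n$ vertices and at most $n-4$ edges, then every properly edge-coloured $K_n$ contains a rainbow copy of $H$.
\end{theorem}

The colouring of Maamoun and Meyniel shows that $n-4$ cannot be replaced by $n-3$ for any $\Delta\geq2$. Let the vertex set be $\mathbb F_2^k$ and give the edge $xy$ the colour $x+y$. The $n-1$ colours sum to zero, and so do the colours on any cycle. A rainbow cycle of length $n-3$ would therefore miss two distinct colours with sum zero, which is impossible.

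The closest earlier result is due to Ehard, Glock and Joos~\cite{EGJ}, whose rainbow blow-up lemma gives Theorem~\ref{thm:main} with $(1-o(1))n$ in place of $n-4$. Montgomery, Pokrovskiy and Sudakov~\cite{MPS20} proved the same approximate bound for all trees, and conjectured~\cite[Conjecture~11.1]{MPS20} that every tree on $n-C$ vertices has a rainbow copy, for an absolute constant $C$. M\"uyesser and Pokrovskiy~\cite{MP25} confirmed this for bounded degree trees when the colouring is given by addition in an abelian group. For arbitrary colourings, it is proved in~\cite{Bo26} that there is a rainbow cycle with at least $n-C$ vertices, for an unspecified constant $C$. Finally, the authors of~\cite{Ar26} asked for a rainbow $r$-th power of a cycle on $n/r-o(n)$ vertices. That estimate follows from~\cite{EGJ}, and Theorem~\ref{thm:main} comes within $3/r$ of the upper bound $(n-1)/r$, which holds for even $n$.

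\begin{corollary}
For fixed $\Delta$ and $r$ and sufficiently large $n$, every properly edge-coloured $K_n$ contains
\begin{enumerate}[(i)]
\item a rainbow copy of every tree with at most $n-3$ vertices and maximum degree at most $\Delta$;
\item a rainbow cycle of every length from $3$ to $n-4$;
\item a rainbow $r$-th power of $C_k$ for every $3\leq k\leq (n-4)/r$.
\end{enumerate}
\end{corollary}

The proof of Theorem~\ref{thm:main} is by absorption. We first embed a small part of $H$ so that it can be rearranged, on the same vertices, to avoid almost any prescribed set of reserved colours of the right size. We then embed the rest of $H$, using up the colours that were not reserved, and rearrange the first part to remove all repetitions. The difficulty is that moving one vertex of $H$ changes several colours at once, while the colouring may or may not have algebraic invariants such as the sum above. We do not try to identify these invariants. Instead, we use the entropy of a random walk to show that, for almost every $4$-cycle of $K_n$, the colours of two opposite edges can be traded for the other two with no further effect. Such trades reduce any discrepancy to three colours. A covering argument then shows that few trades need to be prepared in advance.

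Colour switchers for arbitrary proper colourings are central to Montgomery's work on the Ryser--Brualdi--Stein conjecture~\cite{Mo23}, on which~\cite{Bo26} relies. We use no result from these two papers, but we do use Montgomery's distributive absorption~\cite{Mo19}. Comparing random walks through entropy increments is a known technique (see~\cite{BDKY}), and the way we exclude repetitions along a closed walk is inspired by Janzer's counting argument~\cite{Ja23}. The covering argument uses maximal dissociated sets, as in additive combinatorics (see~\cite{Ch02}).

The paper is organized as follows. We build the absorber in Section~\ref{sec:absorber} and prove an almost spanning embedding lemma in Section~\ref{sec:almost}. In Section~\ref{sec:complete} we combine them to prove Theorem~\ref{thm:main}. Section~\ref{sec:remarks} contains some remarks and open problems.

\section{Building the absorber}\label{sec:absorber}

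Throughout the paper, $n$ is sufficiently large and $\varphi$ is a proper edge-colouring of the complete graph on an $n$-set $V$. Vertices of $V$ and colours are both called \emph{resources}. Fix $0<\eps\leq 1/1000$ and put $\gamma=n^{-2\eps}$. A colour is \emph{large} if its edges cover at least $(1-\gamma)n$ vertices, and \emph{small} otherwise. Let $\cC$ be the set of large colours, and call $\varphi$ \emph{near-optimal} if $|\cC|\geq(1-\gamma)n$.

In this section we fix an integer $d\geq1$ and assume that $\varphi$ is near-optimal. Then $|\cC|=(1+O(\gamma))n$, and at most $\gamma n^2$ edges have small colours. A random variable is \emph{nearly uniform} if its total variation distance $\tv$ from the uniform distribution is $o(1)$.

Consider $t$ disjoint $d$-sets of vertices, called \emph{bases}, and $t$ further vertices, called \emph{centres}. A \emph{state} is a bijection between the bases and the centres; it determines $t$ disjoint cliques of order $d+1$. Given a family $\cS$ of sets of colours, we call this structure an \emph{$\cS$-gadget} if there is a set $P$ of \emph{private} colours such that
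\begin{itemize}
\item $P$ contains all colours inside the bases and is disjoint from every $S\in\cS$;
\item for every $S\in\cS$, there is a state whose cliques together use each colour of $P\cup S$ exactly once, and no other colour.
\end{itemize}
We say that this state \emph{uses} $S$. The \emph{interior} of the gadget consists of its vertices and private colours, and its \emph{size} is the size of the interior. Later, each clique will host a vertex of degree $d$ in $H$ and its neighbours, so that changing the state does not affect the rest of the embedding.

\subsection{A random walk on colours}

For distinct $y,y'\in V$, the rule $\varphi(xy)\mapsto\varphi(xy')$, over all $x\notin\{y,y'\}$ for which both colours are large, is a partial injection of $\cC$. Extend it to a permutation $\pi_{yy'}$ of $\cC$, in such a way that $\pi_{y'y}=\pi_{yy'}^{-1}$, and let $\pi_{yy}$ be the identity. An application of $\pi_{yy'}$ to a colour is \emph{real} if it is given by the rule, and $x$ is then its \emph{pivot}.

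Fix $a\in\cC$ and choose $(y,y')\in V^2$ uniformly. Counting the pairs $(x,y')$ shows that the application to $a$ is real with probability $1-O(\gamma)$. Since $\varphi$ is proper, any given pivot, and any given value of $\pi_{yy'}(a)$, arises in a real application with probability at most $1/n$. In particular,
\begin{equation}\label{eq:uniform}
\pi_{yy'}(a)\text{ is nearly uniform on $\cC$, for every fixed }a\in\cC.
\end{equation}
We use two random operations, each with its own uniform pair $(y,y')$.
\begin{itemize}
\item A \emph{move} replaces a pair of colours $(a,b)$ by $(\pi_{yy'}(a),\pi_{y'y}(b))$.
\item A \emph{swap} takes $2d$ colours as inputs, applies $\pi_{yy'}$ to the first $d$, and applies $\pi_{y'y}$ to the last $d$.
\end{itemize}
A swap is \emph{real} if all $2d$ applications are real and $y$, $y'$ and the pivots are distinct. The two groups of pivots then form two bases, with centres $y$ and $y'$. The edges from the centres to their bases carry the inputs in one state, and the outputs in the other. The \emph{labels} of a real swap are its $2d+2$ vertices, its inputs and outputs, and its \emph{base colours}, that is, the colours of the edges inside its bases.

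Fix $k\geq1$ and put $m=2dk$. A \emph{configuration} is an $m\times m$ array of large colours, and $J$ denotes transposition. Divide each row, and each column, into $k$ blocks of $2d$ consecutive cells. A \emph{row layer} performs independent swaps on all row blocks, and a \emph{column layer} does the same on all column blocks. A \emph{mixing layer} performs one operation chosen uniformly from the following list: doing nothing, a swap on the first $2d$ diagonal cells, or exchanging any two cells that share a row or a column.

The \emph{walk} $X_0,X_1,\dots$ applies a row layer, a column layer and a mixing layer, repeatedly in this order. We regard the random choices as part of the walk, and an output of one swap that becomes an input of another counts as a single label. Once its random choices are fixed, each operation permutes the configurations, so the uniform distribution is stationary. A swap is undone by interchanging $y$ and $y'$. Hence, if $X_0$ is uniform and $T\equiv2\pmod 3$, then
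\begin{equation}\label{eq:reverse}
\text{the reversed walk $JX_T,\dots,JX_0$ has the same law as $X_0,\dots,X_T$.}
\end{equation}
The layers are arranged so that \emph{no two inputs of a swap are outputs of the same earlier swap}. Indeed, any two of a row, a column and the diagonal share at most one cell, and after an exchange within a row or a column, each row still holds one entry from each of the previous columns.

Call a label \emph{spread} if it takes any given value with probability $O(1/n)$. Here, and whenever we bound the probability of a coincidence of labels, we discard the outcomes in which some swap is not real.

\begin{lemma}\label{lem:labels}
Consider a walk with $T=O(\log^3n)$ layers, and condition on the operation selected in each mixing layer.
\begin{enumerate}[(i)]
\item Given $X_0$, every label is spread, apart from the entries of $X_0$ and the base colours of the first layer.
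\item If $X_0$ is uniform, then with probability $1-O(T\gamma)$ all swaps are real and all labels are distinct.
\end{enumerate}
\end{lemma}

\begin{proof}
Perform the swaps one at a time. The vertices and outputs of a swap are spread given everything before it. A base colour is determined by a centre and two inputs $a,b$. As $\varphi$ is proper, it is an injective function of $a$ when $b$ and the centre are fixed.

For (i), note that after the first layer $a$ and $b$ are outputs of different swaps, and the later one is spread given the earlier one.

For (ii), the inputs of each swap are uniform. So the swap is real with probability $1-O(\gamma)$, and its vertices are within distance $O(\gamma)$ of a uniform element of $V^{2d+2}$. Thus its labels are distinct with probability $1-O(\gamma)$. It remains to compare a base colour of a swap $s$, determined by inputs $a,b$, with a label of an earlier swap $s'$. We treat each entry of $X_0$ as the label of an earlier operation on one cell.

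If $a$ or $b$ is produced after $s'$, then the one produced last is spread given the other and the labels of $s'$. Otherwise both are present just after $s'$, and one of them lies in a cell on which $s'$ does not act. This entry is uniform, and independent of the other and of the labels of $s'$. In both cases the coincidence has probability $O(1/n)$. A union bound over the $O(T^2)$ pairs of labels finishes the proof.
\end{proof}

Write $\Ent$ for Shannon entropy. Extend the stationary walk to negative times and put $h(t)=\Ent(X_2\mid X_{2-t})$ for $t\geq0$. By the Markov property $h$ is non-decreasing, and $h(t)\leq m^2\log|\cC|=O(\log n)$. By periodicity, $\Ent(X_T\mid X_t)=h(T-t)$ whenever $t\leq T$ and $T\equiv2\pmod3$.

Among the $\Omega(\log\log n)$ powers $L$ of $8$ with $\log^2n\leq L\leq(\log^3n)/8$, there is one with $h(8L)-h(L)=o(\log n)$. By averaging again, we can fix $T\equiv 2\pmod 3$ with $4L\leq T\leq7L$ such that
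\begin{equation}\label{eq:T}
h(T+1)-h(T)=o(1)\qquad\text{and}\qquad h(T)-h(\lfloor T/4\rfloor)=o(\log n).
\end{equation}
Let $\Phi_w$ be the law of $X_T$ given $X_0=w$. The next lemma says that this law barely notices a move, although the walk never performs one.

\begin{lemma}\label{lem:mix}
Let $w$ be a uniform configuration, and obtain $w'$ from $w$ by a fixed bounded sequence of permutations of the cells and independent moves on pairs of cells. Then $\E\,\tv(\Phi_{w'},J\Phi_w)=o(1)$.
\end{lemma}

\begin{proof}
Call a random operation $\theta$, independent of $w$, \emph{negligible} if $\E\,\tv(\Phi_{\theta w},\Phi_w)=o(1)$. The mixing layer from $X_{-1}$ to $X_0$ has mutual information $h(T+1)-h(T)=o(1)$ with $X_T$, given $X_{-1}$. By Pinsker's inequality, the expected distance between $\Phi_{X_0}$ and the law of $X_T$ given $X_{-1}$ is $o(1)$. Each operation in the list, including the identity, has probability $\Omega(1)$, so each of them is negligible. The exchanges in the list generate all permutations of the cells. By the triangle inequality, every permutation is negligible, and hence so is a swap on any ordered set of $2d$ cells.

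To perform a move on cells $i,j$, take $2d-1$ other cells $e_2,\dots,e_{2d}$. Apply the swap with pair $(y,y')$ to $(i,e_2,\dots,e_{2d})$, and then the swap with pair $(y',y)$ to $(j,e_2,\dots,e_{2d})$. The intermediate configuration is uniform and independent of $(y,y')$, so both steps are negligible. Therefore moves are negligible, and $\E\,\tv(\Phi_{w'},\Phi_w)=o(1)$.

Finally, \eqref{eq:reverse} gives $\Phi_u(v)=\Phi_{Jv}(Ju)$ for all configurations $u,v$. Summing over $u$ and $v$, we get $\E\,\tv(\Phi_w,J\Phi_w)=\E\,\tv(\Phi_{Jw},\Phi_w)=o(1)$.
\end{proof}

\subsection{Switching colours}

Call an expression $a_1+\dots+a_k-b_1-\dots-b_k$ \emph{switchable} if its $2k$ colours are distinct and, for every set $F$ of at most $n^{1-\eps}$ resources, there is a $\{\{a_1,\dots,a_k\},\{b_1,\dots,b_k\}\}$-gadget of size at most $\log^4n$ whose interior avoids $F$.

\begin{lemma}\label{lem:switch}
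Let $k$ be fixed and let $A=(a_1,\dots,a_k)$ be uniform in $\cC^k$. Obtain $B=(b_1,\dots,b_k)$ from $A$ by a fixed bounded sequence of independent moves that involves every coordinate. Then $\sum a_i-\sum b_i$ is switchable with high probability.
\end{lemma}

\begin{proof}
Both $A$ and $B$ are uniform, and each $b_i$ is nearly uniform given $A$ by~\eqref{eq:uniform}. So the $2k$ colours are distinct with high probability. For each pair $(A,B)$ with distinct colours that is not switchable, fix a set $F=F(A,B)$ witnessing this, and put $F=\emptyset$ for the other pairs. It suffices to find, with high probability, a gadget avoiding $F$.

Form a configuration $w$ by placing $a_i$ in the \emph{marked} cell $(2di,2di)$ for each $i$, and independent uniform colours, the \emph{padding}, in all other cells. Obtain $w'$ from $w$ by replacing $A$ with $B$ and then transposing. By Lemma~\ref{lem:mix}, given $(w,w')$ we can sample $X_T\sim\Phi_w$ and $X'_T\sim\Phi_{w'}$ so that $X'_T=JX_T$ with high probability. Now sample independently a walk $\bX$ conditioned to run from $w$ to $X_T$, and a walk $\bX'$ conditioned to run from $w'$ to $X'_T$.

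Given $(w,w')$, each of $\bX$ and $\bX'$ on its own is an unconditioned walk. By Lemma~\ref{lem:labels}(ii), with high probability each has only real swaps and distinct labels. Given $(A,B)$, all their labels other than the marked initial entries are spread. This follows from Lemma~\ref{lem:labels}(i), since each base colour of a first layer is an injective function of some padding entry. So with high probability these labels avoid $F\cup A\cup B$.

\begin{claim}\label{claim:disjoint}
With high probability, the only labels common to $\bX$ and $\bX'$ are the padding and the entries of $X_T$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:disjoint}]
Let $Y$ consist of the layers $t+1,\dots,t+\ell$ of $\bX'$. Given $(w,w',\bX,X'_t,X'_T)$, the law of $Y$ depends only on $(X'_t,X'_T)$. Compare it with the law of a \emph{fresh} run of the same layers from $X'_t$, with independent random choices. The expected relative entropy between the two laws is
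\[
I(Y;X'_T\mid X'_t)=h(T-t)-h(T-t-\ell).
\]
For probability measures $\mu,\nu$, an event $E$ and $s>0$, the variational formula for relative entropy gives $s\mu(E)\leq D(\mu\|\nu)+e^s\nu(E)$. Take $s=(\eps/4)\log n$. If an event $E$ has probability at most $n^{-\eps/2}$ when $Y$ is replaced by a fresh run, then its true probability satisfies
\begin{equation}\label{eq:transfer}
\Prob(E)=O\left(\frac{h(T-t)-h(T-t-\ell)}{\log n}+n^{-\eps/4}\right).
\end{equation}
By~\eqref{eq:reverse}, the same holds for the reversal of $\bX'$. We apply this in three ways.

First, take $\ell=4$ and $t\leq T/2$ divisible by $3$. Let $E$ be the event that some label of $Y$, other than an entry of $X'_t$ or a base colour of layer $t+1$, is a label of $\bX$. For a fresh run this has probability $O(T/n)$, by Lemma~\ref{lem:labels}(i). When we sum~\eqref{eq:transfer} over $t$, each increment of $h$ is counted at most twice, so the total is $o(1)$ by~\eqref{eq:T}. Do the same for the reversal of $\bX'$. Consecutive choices of $Y$ overlap in a layer, so we have dealt with all labels of $\bX'$ except its initial and final entries and the base colours of its first and last layers.

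Second, let $Y$ be the first layer, and let $E$ be the event that one of its base colours is a label of $\bX$. Consider a fresh run. By Lemma~\ref{lem:labels}(ii) and the spreadness given $(A,B)$, its base colours avoid the entries of $w$ with probability $1-O(\gamma)$. By Lemma~\ref{lem:labels}(i), the only other labels of $\bX$ that need attention are the base colours of its first layer. Undo the transposition in $w'$. We are then comparing a colour determined by two cells of a row block with a colour determined by two cells of a column block. These blocks share at most one cell, and if both contain a marked cell then they share no unmarked cell. So some padding entry is involved in exactly one of the two colours, and they agree with probability $O(1/n)$. Hence~\eqref{eq:transfer} applies, and $\Prob(E)=o(1)$.

Third, let $Y$ be the first layer of the reversal of $\bX'$, and let $E$ be the event that $JX'_T=X_T$ and a base colour of $Y$ is a label of $\bX$. When $JX'_T=X_T$, a fresh run simply continues $\bX$ by an idle mixing layer and a row layer. So~\eqref{eq:transfer} applies by Lemma~\ref{lem:labels}(ii), and again $\Prob(E)=o(1)$.
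\end{proof}

Take all the bases and centres of the two walks. In one state, let the swaps of $\bX$ carry their inputs and the swaps of $\bX'$ their outputs. In the other state, do the opposite. Both states use the padding, the entries of $X_T$, the intermediate entries and the base colours exactly once. In addition, the first uses $A$ and the second uses $B$. This is the required gadget, and its size is $O(T)\leq\log^4n$.
\end{proof}

We want to add up many switchable expressions, even when the colours that cancel are repeated or forbidden. For this we replace each occurrence of a colour by a random substitute. A \emph{clone} of $a\in\cC$ is an expression $\tilde a=s+s'-t$, where $t\in\cC$ is uniform and $(s,s')$ is the result of a move from $(a,t)$.

Let $\cQ$ be the law of $(a,b,a',b')$, where $(a,b)$ is uniform and $(a',b')$ is the result of a move from it. This law is invariant under interchanging $(a,b)$ with $(a',b')$. It is within distance $O(\gamma)$ of the law of
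\begin{equation}\label{eq:fourcycle}
\big(\varphi(xy),\varphi(x'y'),\varphi(xy'),\varphi(x'y)\big)
\end{equation}
for independent uniform vertices $x,x',y,y'$. Draw $(a,b,a',b')$ from $\cQ$, and take conditionally independent clones of its entries, including two clones $\tilde a_1,\tilde a_2$ of $a$. By Lemma~\ref{lem:switch}, each of
\begin{equation}\label{eq:three}
a-\tilde a,\qquad \tilde a_1-\tilde a_2,\qquad \tilde a+\tilde b-\tilde a'-\tilde b'
\end{equation}
is switchable with high probability. Indeed, the first comes from one move. For the second, start from the uniform triple $(s_1,s_1',t_2)$, move from $(s_1,s_1')$ to $(a,t_1)$, and then from $(a,t_2)$ to $(s_2,s_2')$. For the third, start likewise from its six positive terms; two moves produce $a$ and $b$, one turns them into $a'$ and $b'$, and two more produce the clones of $a'$ and $b'$.

Call a clone $\tilde a$ of $a$ \emph{typical} if $a-\tilde a$ is switchable and its difference with a random clone of $a$ is switchable with probability at least $0.99$. Call a quadruple $(a,b,a',b')$ of distinct colours \emph{good} if, with probability at least $0.99$, independent clones of its entries are all typical and make the third expression in~\eqref{eq:three} switchable. By Markov's inequality there is $\eta=o(1)$ such that a quadruple drawn from $\cQ$ is good with probability at least $1-\eta^2$. Call a colour $a\in\cC$ \emph{good} if this probability is at least $1-\eta$ conditionally on the first entry being $a$. All but $o(n)$ large colours are good.

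A \emph{word} $\omega$ is a formal integer combination of colours. Its \emph{degree} is the sum of its coefficients, and its \emph{length} $\|\omega\|$ is the sum of their absolute values. We identify a set of colours with the sum of its elements. Write $\omega\sim_k\omega'$ if $\omega-\omega'$ is a sum of at most $k$ words $\pm(a+b-a'-b')$ with $(a,b,a',b')$ good. These relations preserve the degree, and they can be added and chained, the subscripts adding up.

\begin{lemma}\label{lem:trade}
Let $A,B$ be disjoint sets of colours with $A\sim_kB$, where $k\leq n^{1-2\eps}$. For every set $F$ of at most $n^{1-\eps}/2$ resources, there is an $\{A,B\}$-gadget of size $O(k\log^4n)$ whose interior avoids $F$.
\end{lemma}

\begin{proof}
Write $A-B$ as a signed sum of at most $k$ good quadruples. Pair up occurrences of the same colour with opposite signs, leaving one positive occurrence of each colour of $A$ and one negative occurrence of each colour of $B$.

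Go through the quadruples in turn, and choose typical clones for the four entries. We require that the cloned quadruple is switchable, that the difference of the clones of any two paired occurrences is switchable, and that the colours of the new clones avoid $F\cup A\cup B$ and all earlier clones. As the earlier clones are typical and each colour of a random clone is nearly uniform, a random choice succeeds with probability at least $0.95-o(1)$.

Now $A-B$ is a sum of $O(k)$ switchable expressions, with suitable signs: one for each cloned quadruple, one for each pair of occurrences, and one of the form $a-\tilde a$ for each unpaired occurrence. Each colour of a clone appears in exactly two of them, with opposite signs. Greedily take gadgets for these expressions whose interiors avoid each other, $F\cup A\cup B$ and the clones. If all of them use their positive parts, then $A$ and every colour of a clone are used exactly once. If all use their negative parts, the same holds with $B$ in place of $A$.
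\end{proof}

The next lemma is the reason why three spare colours are enough.

\begin{lemma}\label{lem:compress}
Let $s\geq3$ be fixed and let $\omega$ be a word of degree $s$ in good colours. For every set $F$ of at most $n/(10s)$ colours, there is a set $Z$ of $s$ good colours, disjoint from $F$, with $Z\sim_{3\|\omega\|}\omega$.
\end{lemma}

\begin{proof}
By~\eqref{eq:uniform}, each output of a move from a fixed pair is nearly uniform. Moreover, for fixed $a$ and uniform $z$, the pair of outputs of a move from $(a,z)$ is nearly uniform, because the second output is uniform and independent of $(y,y')$. If $a$ is good, this move gives a good quadruple with high probability.

We first show that, for any good colours $a_1,a_2,a_3,b$, there are random colours $u$ and $v$, each nearly uniform, such that with high probability
\begin{equation}\label{eq:compress}
a_1+a_2+a_3-b\sim_5u+v.
\end{equation}
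Choose $z_0$ uniformly, and for $i=1,2,3$ let $(s_i,z_i)$ be the result of a move from $(a_i,z_{i-1})$. Each $z_i$ is uniform, and $(z_0,s_1,s_2,s_3)$ is nearly uniform. With high probability,
\[
a_1+a_2+a_3+z_0\sim_3s_1+s_2+s_3+z_3.
\]
Since $(s_1,s_2)$ is nearly uniform, we can sample $t$, using only $(s_1,s_2)$ and new randomness, so that the law of $(b,t,s_1,s_2)$ is within $o(1)$ of $\cQ$ conditioned on its first entry being $b$. Then $(t,s_3,z_0)$ is nearly uniform, and so are the first three entries under $\cQ$. Hence we can sample $u$ so that the law of $(t,s_3,z_0,u)$ is within $o(1)$ of $\cQ$. With high probability $s_1+s_2\sim_1b+t$ and $t+s_3\sim_1z_0+u$, which gives~\eqref{eq:compress} with $v=z_3$.

While $\omega$ has a negative term $-b$, it has at least three positive terms, counted with multiplicity. Apply~\eqref{eq:compress} to these, choosing an outcome in which $u$ and $v$ are good. After at most $(\|\omega\|-s)/2$ steps we reach a sum $a_1+\dots+a_s$ of good colours. Use~\eqref{eq:compress}, with its third and fourth colours equal, to replace $a_1+a_2$ by a random $u+v_2$. For $i=3,\dots,s$, let $(u_i,v_i)$ be the result of a move from $(a_i,v_{i-1})$. By the first paragraph, with high probability these moves give good quadruples and $u,u_3,\dots,u_s,v_s$ are distinct. Each of these colours is nearly uniform, so with probability at least $0.9-o(1)$ all are good and lie outside $F$. We have used at most $5(\|\omega\|-s)/2+s+3\leq3\|\omega\|$ quadruples.
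\end{proof}

\subsection{The absorber}

We use the following graph of Montgomery (see~\cite{Mo19} and~\cite[Lemma~2.8]{Mo14}).

\begin{lemma}\label{lem:template}
For every sufficiently large $p$ there is a bipartite graph with maximum degree at most $100$ and classes $X$ and $Y_1\cup Y_2$, where $|X|=3p$ and $|Y_1|=|Y_2|=2p$, which has a perfect matching between $X$ and $Y_1\cup Y'$ for every $p$-set $Y'\subseteq Y_2$.
\end{lemma}

A \emph{type} is a sum $\tau$ of three or four good colours, not necessarily distinct. A \emph{$\tau$-token} is a set $Z$ of good colours with $Z\sim_{12}\tau$. By Lemma~\ref{lem:compress}, there are $\tau$-tokens avoiding any $o(n)$ given colours.

\begin{lemma}\label{lem:bank}
Consider $t\leq n^{1-2\eps}$ disjoint tokens of the same type $\tau$. Let $0\leq j\leq t$, and let $\cS$ be the family of unions of exactly $j$ of them. For every set $F$ of at most $n^{1-\eps}/3$ resources, there is an $\cS$-gadget of size $O(t\log^4n)$ whose interior avoids $F$.
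\end{lemma}

\begin{proof}
We may assume $t\geq1$. Every new object below is chosen to avoid $F$ and all previous objects.

We first build a $\{Z'_1,\dots,Z'_{100}\}$-gadget of size $O(\log^4n)$ for any disjoint $\tau$-tokens $Z_1',\dots,Z'_{100}$. Choose $100$ bases and $100$ centres at random. With high probability they span a rainbow clique with good colours, avoid everything that they should, and make every quadruple~\eqref{eq:fourcycle} on four of their vertices good. Take $100$ states that are cyclic shifts of each other, and let $Z_i$ be the set of the $100d$ colours between the centres and their bases in the $i$-th state. These sets are disjoint. Transposing two centres changes the colours by $d$ good quadruples, so $Z_i\sim_{100d}Z_1$.

By Lemma~\ref{lem:compress} there is a set $Z_0\sim_{O(1)}Z_1-\tau$. For each $i$, Lemma~\ref{lem:trade} gives a $\{Z_i,Z'_i\cup Z_0\}$-gadget $G_i$. Take the $i$-th shift, let $G_i$ use $Z_i'\cup Z_0$, and let every other $G_l$ use $Z_l$. This uses each of $Z_0,Z_1,\dots,Z_{100}$ and $Z'_i$ once, as required. The same works for fewer than $100$ tokens, by adding tokens that are never used.

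Now take the graph of Lemma~\ref{lem:template} with $t\leq p=O(t)$. Assign the given tokens to $t$ vertices of $Y_2$, and new $\tau$-tokens to all other vertices of $Y_1\cup Y_2$. For each $x\in X$, build the gadget above for the tokens of its neighbours. Fix $p-j$ of the new tokens in $Y_2$. For any $j$ of the given tokens, a perfect matching yields a state that uses precisely these, the fixed tokens and the tokens of $Y_1$.
\end{proof}

We call this gadget a \emph{bank}. We can now build the absorber.

\begin{lemma}\label{lem:absorber}
Let $R$ be a non-empty set of at most $n^{1-3\eps}$ good colours, let $U_0\subseteq R$, and put $\cU=\{U\subseteq R:U\sim_{7|R|}U_0\}$. For every set $F$ of at most $n^{1-\eps}/4$ resources, there is an $\{R\setminus U:U\in\cU\}$-gadget of size at most $n^{1-2\eps}$ whose interior avoids $F\cup R$.
\end{lemma}

\begin{proof}
We first express all colours of $R$ through a few types. Fix $a_0\in R$ and put $\ell=\lfloor\log^2n\rfloor$. Let $B\subseteq R$ be maximal such that there is no relation $\sum_{b\in B}e_b(b-a_0)\sim_\ell0$ with $e_b\in\{0,\pm1\}$ not all zero. Suppose that $B$ has a subset $B'$ of size $\lceil4\log_2n\rceil$. By Lemma~\ref{lem:compress}, each of the at least $n^4$ words $3a_0+\sum_{b\in I}(b-a_0)$, with $I\subseteq B'$, is related by $\sim_{O(\log n)}$ to a triple of large colours. Two of them give the same triple, contradicting the choice of $B$. Hence $|B|=O(\log n)$.

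Let $\cT=\{3a_0,4a_0\}\cup\{b+2a_0:b\in B\}$, and write $[z]=\sum_{\tau\in\cT}z_\tau\tau$ for $z\in\mathbb Z^{\cT}$. By maximality, for each $a\in R$ the word $a-a_0$ is related by $\sim_\ell$ to a $\{0,\pm1\}$-combination of the words $b-a_0$. Each of $a_0$ and $b-a_0$ is a difference of two types in $\cT$. So there is $g(a)\in\mathbb Z^\cT$ with
\[
[g(a)]\sim_\ell a\qquad\text{and}\qquad\|g(a)\|_1=O(\log n).
\]
For $U\in\cU$, put $z(U)=\sum_{a\in U}g(a)-\sum_{a\in U_0}g(a)$. Then $\|z(U)\|_1=O(|R|\log n)$ and $[z(U)]\sim_{O(|R|\ell)}0$.

Let $\cD$ be a maximal subset of $\{z(U):U\in\cU\}$ whose subset sums are all distinct. Then $2^{|\cD|}\leq(2n|\cD|+1)^{|\cT|}$, so $|\cD|=O(\log^2n)$. By maximality, each $z(U)$ is a $\{0,\pm1\}$-combination of the elements of $\cD$.

For $z\in\mathbb Z^\cT$, let $Z^+(z)$ denote a union of $\max(z_\tau,0)$ tokens of each type $\tau$, and let $Z^-(z)$ denote a union of $\max(-z_\tau,0)$ tokens of each type $\tau$. We take new, disjoint tokens each time. By Lemma~\ref{lem:trade} we can build the following gadgets, which we call \emph{switches}.
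\begin{itemize}
\item For each $a\in R$, a switch that uses $\{a\}\cup Z^-(g(a))$ when off, and $Z^+(g(a))$ when on.
\item For each $z\in\cD\cup(-\cD)$, a switch that uses $Z^-(z)$ when off, and $Z^+(z)$ when on.
\end{itemize}
Let $j_\tau$ be the number of $\tau$-tokens left unused when exactly the switches of the colours in $U_0$ are on. For each $\tau\in\cT$, add a bank that can use any $j_\tau$ of the $\tau$-tokens of the switches. The whole construction involves $|R|\log^{O(1)}n\leq n^{1-2\eps}$ resources, so the tokens and interiors can be chosen in turn, disjoint from each other and from $F\cup R$.

Given $U\in\cU$, turn on exactly the switches of the colours in $U$. The colours of $R$ now in use are those of $R\setminus U$, and the numbers of tokens in use have changed by $z(U)$. Turn on switches from $\cD\cup(-\cD)$ with sum $-z(U)$. Then exactly $j_\tau$ tokens of each type $\tau$ are unused, and the banks use them.
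\end{proof}

\section{Embedding almost everything}\label{sec:almost}

The absorber can deal only with a leftover much smaller than itself. We therefore need an almost spanning embedding whose error does not depend on how much has been set aside. We first show how to round a random embedding that uses each resource at most once on average, and then we find such a random embedding. In this section $\varphi$ need not be near-optimal.

We use McDiarmid's inequality: if changing the $i$-th of some independent variables changes $Y$ by at most $b_i$, then $\Prob(|Y-\E Y|\geq t)\leq2\exp(-2t^2/\sum b_i^2)$. We also use the following theorem of Ehard, Glock and Joos, in which $\omega(M)=\sum_{e\in M}\omega(e)$.

\begin{theorem}[{\cite[Theorem 1.2]{EGJm}}]\label{thm:EGJ}
Let $\delta\in(0,1)$, $r\geq2$ and $\zeta=\delta/(50r^2)$, and let $D$ be sufficiently large. Let $G$ be an $r$-uniform hypergraph with maximum degree at most $D$, maximum codegree at most $D^{1-\delta}$ and at most $\exp(D^{\zeta^2})$ edges. Given at most $\exp(D^{\zeta^2})$ functions $\omega:E(G)\to\mathbb R_{\geq0}$ with $\omega(E(G))\geq D^{1+\delta}\max_e\omega(e)$, there is a matching $M$ with $\omega(M)=(1\pm D^{-\zeta})\omega(E(G))/D$ for each of them.
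\end{theorem}

\begin{lemma}\label{lem:fractional}
For every $k$ and $\delta\in(0,1)$ there is $\delta'>0$ with the following property. Consider a hypergraph with at most $n^2$ edges, each of size at most $k$, and weights $w(e)\geq0$ whose total is at most $1+n^{-\delta}$ at each vertex and at most $n^{-\delta}$ at each pair of vertices. Given at most $n^5$ functions $\omega$ from the edges to $[0,n^{-\delta}]$ with $\sum_ew(e)\omega(e)\leq2$, there is a matching $M$ with $|\omega(M)-\sum_ew(e)\omega(e)|\leq n^{-\delta'}$ for each of them.
\end{lemma}

\begin{proof}
Add $\lceil n^\delta\rceil$ new singleton edges of weight $1$. Extend each $\omega$, and also the zero function, by the value $n^{-\delta}$ on these edges. Replace each edge $e$ by $\lfloor n^3w(e)\rfloor$ copies, each padded to size $k+1$ with its own new vertices. Theorem~\ref{thm:EGJ} applies with $D=(1+n^{-\delta})n^3$ and with $\delta/4$ in place of $\delta$. Subtract the estimate for the extended zero function from each of the other estimates.
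\end{proof}

\subsection{Rounding a random embedding}

Let $H'$ be a graph with at most $n$ vertices, at most $n$ edges and maximum degree at most $\Delta$. Let $V(H')=S\cup P$ be a partition, let $f:S\to V$ be injective, and let $V'\subseteq V\setminus f(S)$. Call $f$ \emph{generic} if, for any two colours $a,b$, at most $n^{1/4}$ pairs of vertices of $S$ with a common neighbour in $P$ are mapped to the ends of a two-edge path coloured $a,b$.

Let $C'$ be a set of colours. A \emph{scheme} is a random extension of $f$ of the following kind. The set $P$ is split into at most $\Delta+3$ independent sets, called \emph{levels}, which are processed in order after $S$. Each $q\in P$ gets an image $y$ with probability $\mu_q(y\mid\mathbf x)\leq n^{-0.99}$, where $\mathbf x$ lists the images of its earlier neighbours. We require that $y$ lies in $V'$ and is joined to each entry of $\mathbf x$ by an edge with colour in $C'$. We say that $q$ \emph{uses} $y$ and these colours. Different vertices may use the same resource, and the \emph{load} of a resource is the expected number of vertices that use it.

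\begin{lemma}\label{lem:round}
There is $c=c(\Delta)\in(0,1)$ such that the following holds. If $f$ is generic and there is a scheme with all loads at most $1$, then $f$ extends injectively to all but at most $n^{1-c}$ vertices of $P$, so that the new images lie in $V'$ and the new edges have distinct colours in $C'$.
\end{lemma}

\begin{proof}
We first check that, for any two resources, the expected number of vertices using both is at most $n^{-1/2}$. A vertex $q$ can use them as $y$ and $\varphi(xy)$, or as $\varphi(xy)$ and $\varphi(x'y)$. If one of the neighbours involved is in $P$, then the image of the last such neighbour and $y$ are both determined, given the image of the other neighbour if there is one. The probability is then at most $n^{-1.98}$. Otherwise it is at most $n^{-0.99}$, and it is zero for all but $O(n^{1/4})$ vertices $q$, because $f$ is injective and generic.

Let $A(q)$ consist of $q$ and its \emph{ancestors}, the vertices of $P$ from which $q$ can be reached along a path with increasing levels. Split the levels into a total of $\ell=O_\Delta(1)$ \emph{rounds}, so that any two vertices of a round are at distance more than $2\Delta+4$. Then $A(q)$ meets each round at most once, and each vertex lies in $O(1)$ of the sets $A(q)$. A \emph{pattern} for $q$ is an assignment of images to $A(q)$.

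Let $\lambda_j(r)$ be the part of the load of $r$ that comes from round $j$, and put
\[
\theta=n^{-1/(100(\Delta+1)\ell)},\qquad p_j(r)=\frac{\lambda_j(r)+\theta}{1+\ell\theta}.
\]
Independently put each resource $r$ in at most one of $\ell$ \emph{pools}, choosing pool $j$ with probability $p_j(r)$. For $q$ in round $j$, define
\[
\nu_q(y\mid\mathbf x)=\mu_q(y\mid\mathbf x)\prod_{r\text{ used by }q}\frac{\mathbf 1[r\text{ is in pool }j]}{p_j(r)}
\]
if the entries of $\mathbf x$ are distinct, and $\nu_q(y\mid\mathbf x)=0$ otherwise. The \emph{weight} of a pattern is the product of its factors $\nu$. It is zero if the pattern repeats a resource, and it is at most $O(n^{0.01})$ times the probability of the pattern. The \emph{weight} of a resource, or of a pair of resources, is the total weight over all $q$ of the patterns for $q$ in which $q$ uses it. We can choose the pools so that
\begin{enumerate}[(i)]
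\item $\sum_y\nu_q(y\mid\mathbf x)=1\pm\theta$ for all $q$ and all $\mathbf x$ with distinct entries;
\item every resource has weight at most $1+(\ell+1)\theta$;
\item every pair of resources has weight $O(n^{-0.49})$.
\end{enumerate}
Indeed, (iii) always holds. The sum in (i) has mean $1$. Its terms are $O(n^{0.01}\mu_q(y\mid\mathbf x))$ and each resource affects $O(1)$ of them, so McDiarmid's inequality applies with $\sum b_i^2=O(n^{-0.97})$. For (ii), condition on $r$ being in pool $j$. Its mean weight is then at most $\lambda_j(r)/p_j(r)\leq1+\ell\theta$. Another resource $r'$ changes this weight by $O(n^{0.01}m_{r'})$, where $m_{r'}$ is the expected number of $q$ such that $q$ uses $r$ and some vertex of $A(q)$ uses $r'$. We have $\sum_{r'}m_{r'}=O(1)$. Also $m_{r'}\leq n^{-1/2}+O(n^{-0.99})$, where the second term accounts for ancestors using $r'$. So $\sum b_i^2=O(n^{-0.48})$, and a union bound gives (i) and (ii).

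We now embed the rounds in order, each within its own pool. A vertex is abandoned if one of its ancestors was not embedded. After each round we update the weights, replacing the factor of each vertex in that round by the indicator that it was embedded as the pattern prescribes. Let $W$ be the total weight of all patterns for all $q$. By (i), initially $W=(1+O(\theta))|P|$. We maintain, for some $\delta_i>0$ depending only on $\Delta$ and $i$, that after $i$ rounds $W/n=|P|/n\pm n^{-\delta_i}$, the resources in later pools have weight at most $1+n^{-\delta_i}$, and the pairs in later pools have weight at most $n^{-\delta_i}$.

For round $i+1$, form a hypergraph with an edge $e=(p,y)$ for each vertex $p$ of the round that is not abandoned and each $y$ with $w(e):=\nu_p(y\mid\mathbf x)>0$. The edge consists of $p$ and the resources it would use. A matching $M$ is a valid way of embedding part of the round, and the weight conditions of Lemma~\ref{lem:fractional} hold by induction, by (i) and since $w(e)=O(n^{-0.98})$.

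Each pattern contains at most one vertex of the round. Therefore each quantity that we must maintain equals $w_0+\sum_ew(e)\omega(e)$ before the round and $w_0+\omega(M)$ after it, for some $w_0\geq0$ and $\omega\geq0$. Moreover, $\omega(e)=O(n^{-0.98})$. For $W/n$ this is due to the division by $n$. For a resource or pair in a later pool, it holds because each of the $O(1)$ later vertices $q$ with $p\in A(q)$ uses a given resource with conditional probability $O(n^{-0.99})$. Thus Lemma~\ref{lem:fractional} gives a matching that continues the induction. After the last round, $W$ is the number of embedded vertices of $P$.
\end{proof}

\subsection{Balancing the loads}

We keep the notation above, and let $e'$ be the number of edges of $H'$ with an end in $P$.

\begin{lemma}\label{lem:balance}
Suppose that $(1-\beta)n\leq|P|\leq|V'|$ and $e'\geq(1-\beta)n$. Suppose also that every vertex of $V'$, and the image of every vertex of $S$ with a neighbour in $P$, is joined to at least $(1-\beta)n$ vertices of $V'$ by colours of $C'$. Then there is a scheme with all loads at most $1$, provided that either
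\begin{enumerate}[(a)]
\item $\beta=o(1)$ and $C'$ consists of exactly $e'$ large colours, or
\item $\beta=O(\gamma^4)$ and $\varphi$ is not near-optimal.
\end{enumerate}
\end{lemma}

\begin{proof}
As $|S|\leq\beta n$, there is an induced matching of size $\Omega(n)$ in $H'[P]$ with no neighbours in $S$. Call $k_E$ of its edges \emph{adjusting edges}, and call one end of each of $k_V$ other edges an \emph{adjusting vertex}; we choose $k_E$ and $k_V$ below. The adjusting vertices and the ends of adjusting edges form the first two levels. The remaining vertices of $P$ are \emph{ordinary}, and form $\Delta+1$ further levels.

Map each ordinary vertex uniformly to a vertex of $V'$ that is joined by colours of $C'$ to the images of its earlier neighbours. Each choice has probability at most $\xi=1/((1-\Delta\beta)n)$. Every non-adjusting edge with an end in $P$ has an ordinary later end, so it gets any given colour with probability at most $\xi$. Map each adjusting vertex according to a distribution $\alpha$ on $V'$ with all values at most $1/k_V$.

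In case (a), take $k_E=k_V=k=\Omega(n)$. Let $\alpha'$ be a distribution on $C'$ with all values at most $1/k$. For each adjusting edge, draw a colour from $\alpha'$, and then a uniform ordered edge of that colour inside $V'$. There are $(1-o(1))n$ such ordered edges, and each vertex of $V'$ sees all but $o(n)$ colours of $C'$ inside $V'$. So each end takes each value in $V'$ with probability $(1+o(1))/n$, and the conditional probabilities for the second end are $O(1/n)$. Hence we have a scheme.

For $v\in V'$, let $s(v)$ be $1$ minus the expected number of vertices, other than adjusting vertices, that are mapped to $v$. For $a\in C'$, let $s(a)$ be $1$ minus the expected number of non-adjusting edges with an end in $P$ that get colour $a$. These numbers lie in $[0,1]$, since $(n-k)(1+o(1))/n\leq1$, and
\[
\sum_{v\in V'}s(v)=|V'|-|P|+k\geq k,\qquad\sum_{a\in C'}s(a)=k.
\]
Normalising $s$ on $V'$ and on $C'$ gives a new pair of distributions with values at most $1/k$, which depends continuously on $(\alpha,\alpha')$. By Brouwer's theorem this map has a fixed point. There $k\alpha(v)\leq s(v)$ and $k\alpha'(a)=s(a)$, so all loads are at most $1$.

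In case (b), take $k_E=\lceil\gamma^3n\rceil$ and $k_V=\lceil10\gamma^2n\rceil$. Every vertex sees at least $\gamma n-1$ small colours, so each vertex of $V'$ has at least $\gamma n/2$ neighbours in $V'$ through small colours of $C'$. Map the first end of each adjusting edge uniformly to $V'$, and the second end uniformly to such a neighbour. This is a scheme. The load of a large colour is at most $(n-k_E)\xi\leq1$.

Now consider a small colour. An edge with two ordinary ends gets it with probability at most $(1-\gamma)n\xi^2$. There are $O(\gamma^2n)$ other non-adjusting edges, so its load is at most
\[
(1-\gamma)(n\xi)^2+O(\gamma^2n\xi)+\frac{2k_E}{\gamma n}=1-\gamma+O(\gamma^2)\leq1.
\]
Finally, define $s(v)$ as before. We have $1-s(v)\leq(n-k_V)\xi+2k_E/(\gamma n)\leq1$, so the same fixed point argument, for $\alpha$ alone, makes all vertex loads at most $1$.
\end{proof}

\section{Completing the embedding}\label{sec:complete}

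We begin with some reductions. We may assume that $\Delta\geq3$ and, by adding isolated vertices and then edges between vertices of degree at most two, that $H$ has exactly $n$ vertices and $n-4$ edges. By merging colours, we may assume that any two colour classes share a vertex. If the smallest class covers $t$ vertices, there are then at most $\min(tn,n^2/t)\leq n^{3/2}$ colours.

For some $1\leq d\leq\Delta$, there are $\Omega(n)$ vertices of degree $d$ in $H$ at pairwise distance at least $10$. Call them \emph{sites}. With $c$ from Lemma~\ref{lem:round}, set
\[
\eps=\frac{c}{1000\Delta},\qquad\gamma=n^{-2\eps},\qquad\rho=\gamma^4,\qquad\sigma=\rho^{4\Delta},
\]
and note that $n^{-c}=o(\sigma^2)$. We need the following theorem of Gy\'arf\'as and S\'ark\"ozy.

\begin{theorem}[\cite{GS14}]\label{thm:GS}
Every properly edge-coloured graph with minimum degree $\delta$ and at least $4\delta-3$ vertices has a rainbow matching of size $\delta$.
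\end{theorem}

Suppose that $\varphi$ is near-optimal. The graph of small colours has minimum degree between $n-1-|\cC|$ and $2\gamma n$. So it has a rainbow matching $M_0$ with $\max(0,n-1-|\cC|)\leq\gamma n$ edges. Only $o(n^2)$ edges have colours that are not good. Hence we can fix a set of $(1-o(1))n$ vertices outside $M_0$, called \emph{normal}, each of which lies in only $o(n)$ such edges. If $\varphi$ is not near-optimal, put $M_0=\emptyset$, and call every colour good and every vertex normal.

The next lemma provides the reserved colours, and a simple absorber for vertices. A \emph{cone} is a clique made of a base $X$ of size $d$ and a centre $y$, and its \emph{spokes} are the edges at $y$.

\begin{lemma}\label{lem:reserve}
There are a set $R_0$ of good colours, a set $V_0$ of at most $2\sigma n$ normal vertices, and a family $\cK$ of at most $\rho n$ vertex-disjoint cones on normal vertices outside $V_0$, with the following properties.
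\begin{enumerate}[(i)]
\item The edges of the cones have distinct good colours outside $R_0$, and every vertex sees at most $2\rho n$ colours of $R_0$.
\item For every normal vertex $v$ and every set $N$ of at most $\Delta$ other normal vertices, there are at least $\rho^{3\Delta}n$ cones $(X,y)\in\cK$, disjoint from $N\cup\{v\}$, such that the edges from $v$ to $X$ and from $y$ to $N$ have distinct colours in $R_0$.
\item If $\varphi$ is near-optimal, then $\rho n/2\leq|R_0|\leq2\rho n$, and every good colour has at least $\sigma^2n/4$ edges inside $V_0$. Moreover, for every triple $Z$ of good colours, $R_0$ contains at least $\rho^3n/200$ disjoint triples $Z'\sim_9Z$.
\end{enumerate}
If $\varphi$ is not near-optimal, we may take $V_0=\emptyset$.
\end{lemma}

\begin{proof}
Put each good colour in $R_0$ with probability $\rho$ and, in the near-optimal case, each normal vertex in $V_0$ with probability $\sigma$. Sample $\lfloor\rho n\rfloor$ uniform tuples $(X,y)\in V^{d+1}$. All these choices are independent. Keep a tuple in $\cK$ if it consists of distinct normal vertices outside $V_0$, spans distinct good colours outside $R_0$, and shares no vertex or colour with another sampled tuple.

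In the near-optimal case, Lemma~\ref{lem:compress} gives at least $n/100$ disjoint triples $Z'\sim_9Z$ of good colours for each $Z$. So (i), (iii) and the bound on $|V_0|$ hold with high probability, by Chernoff's inequality.

For (ii), fix $v$ and $N$. With high probability, the edges of a random tuple, together with the edges from $v$ to $X$ and from $y$ to $N$, have distinct good colours. Any given tuple conflicts with another sampled tuple with probability $O(\rho)$. Hence the expected number of cones counted in (ii) is at least $\rho^{2\Delta+1}n/2$. The cones of $\cK$ are disjoint in vertices and colours, so each of the $O(n^{3/2})$ random choices changes this number by $O(1)$. As $\rho^{3\Delta}n\geq n^{0.9}$, McDiarmid's inequality and a union bound give (ii).
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $R_0$, $V_0$ and $\cK$ from Lemma~\ref{lem:reserve}, and let $R$ consist of $R_0$ and the $d|\cK|$ colours of the spokes. To \emph{place} a cone means to map an unused site to its centre and the neighbours of that site to its base. We place an edge by mapping a site and one neighbour to it, and a vertex by mapping a site to it. Only $o(n)$ sites will be needed. Suppose first that $\varphi$ is near-optimal.

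\medskip\noindent\emph{Step 1: the absorber.}
Set aside $\lceil2\sigma n\rceil$ sites, and let $Q$ be the set of vertices of $H$ within distance two of them. Let $e_Q=O(\sigma n)$ be the number of edges with an end in $Q$, and put
\[
u=e_Q+d|\cK|+3\leq|R|.
\]
Fix $U_0\subseteq R$ of size $u$. Apply Lemma~\ref{lem:absorber}, avoiding $V_0$ and all resources of $M_0$ and $\cK$. Place the cliques of the absorber, in a state that uses $R\setminus U_0$. Place also the cones of $\cK$ and the edges of $M_0$. From now on, a colour is \emph{used} if it appears on an embedded edge of $H$. Until Step 5, we ignore the colours of $R$ that appear on the absorber.

\medskip\noindent\emph{Step 2: exceptional resources.}
For each unused large colour that is not good, greedily place an edge of that colour on unused vertices outside $V_0$. Then place each unused vertex that is not normal. Let $S_0$ be the set of the $o(n)$ vertices of $H$ embedded so far, and let $S$ consist of $S_0$ and its neighbours.

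Embed $S\setminus S_0$ one vertex at a time. Choose each image uniformly among the unused vertices outside $V_0$ for which the new edges have unused colours outside $R$. There are always at least $n/2$ choices, all of them normal. Put $H'=H-Q$ and $P=V(H')\setminus S$, and note that no vertex of $S_0$ has a neighbour outside $S$. For two fixed colours, each choice creates a pair counted in the definition of genericity with probability $O(1/n)$, and it creates $O(1)$ such pairs. By a union bound, we may assume that the resulting embedding $f$ of $H[S]$ is generic.

\medskip\noindent\emph{Step 3: using up the colours outside $R$.}
Let $e_0$ be the number of embedded edges with colours outside $R$. The other embedded edges are $|R|-u$ edges of the absorber and the $d|\cK|$ spokes of $\cK$. Therefore
\begin{equation}\label{eq:count}
e'=n-4-e_Q-e_0-(|R|-u)-d|\cK|=n-1-e_0-|R|.
\end{equation}
There are at least $n-1$ colours that are large or appear on $M_0$, and those that are not good have all been used. So we can choose a set $C'$ of exactly $e'$ unused good colours outside $R$. It contains all but $o(n)$ of the good colours.

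Let $V'=V\setminus(f(S)\cup V_0)$. Its vertices are normal, and $|V'|\geq|P|$ because $|V_0|\leq|Q|$. By Lemmas~\ref{lem:balance}(a) and~\ref{lem:round}, we can embed all but $n^{1-c}$ vertices of $P$ into $V'$, with distinct colours from $C'$. At most $\Delta n^{1-c}=o(\sigma^2n)$ colours of $C'$ remain unused. By Lemma~\ref{lem:reserve}(iii), there is a matching inside $V_0$ with exactly these colours. Place its edges on the sites in $Q$. This creates no other embedded edges, and every colour of $C'$ has now been used exactly once.

\medskip\noindent\emph{Step 4: the remaining vertices.}
There remain $O(\sigma n)$ vertices of $H$, and equally many unused vertices of $V$. Take a remaining vertex $q$ and an unused vertex $v$, and let $N$ be the set of images of the embedded neighbours of $q$. The vertices of $N\cup\{v\}$ are normal. Choose a cone $(X,y)$ as in Lemma~\ref{lem:reserve}(ii) that has not been chosen before, and for which the colours from $v$ to $X$ and from $y$ to $N$ are unused. This is possible because each of the $O(\sigma n)$ used colours of $R_0$ excludes at most $\Delta+1$ cones, and $\sigma=o(\rho^{3\Delta})$. Move the site of this cone from $y$ to $v$, and map $q$ to $y$. Repeating this, we embed all of $H$.

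\medskip\noindent\emph{Step 5: absorption.}
The only possible repetitions are now between the colours of $R$ on the absorber and the set $U$ of colours of $R$ on the other edges of $H$. Exactly $e_0+e'$ edges have colours outside $R$. By~\eqref{eq:count}, exactly $|R|-3$ edges have colours in $R$, and so $|U|=u-3$.

The word $U_0-U$ has degree $3$, so Lemma~\ref{lem:compress} gives a triple $Z\sim_{6|R|}U_0-U$ of good colours. Since $|U\cap R_0|=O(\sigma n)=o(\rho^3n)$, Lemma~\ref{lem:reserve}(iii) gives a triple $Z'\subseteq R_0\setminus U$ with $Z'\sim_9Z$. Then $U\cup Z'\sim_{7|R|}U_0$, so the absorber has a state that uses $R\setminus(U\cup Z')$. Passing to this state only permutes the images of the sites of the absorber, and it makes the copy of $H$ rainbow.

\medskip
Finally, suppose that $\varphi$ is not near-optimal. Take $Q=V_0=\emptyset$, place only the cones of $\cK$, and embed their neighbours as in Step 2, so that $|S|=O(\rho n)$ and $f$ is generic. Let $V'=V\setminus f(S)$, and let $C'$ be the set of all unused colours outside $R$. Lemma~\ref{lem:balance}(b) applies with $\beta=O(\rho)$, so by Lemma~\ref{lem:round} we can embed all but $n^{1-c}$ vertices of $H$ without repeating a colour or using $R_0$. Step 4 then completes a rainbow copy of $H$.
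\end{proof}

\section{Concluding remarks}\label{sec:remarks}

We have shown that $n-4$ is the sharp bound on the number of edges that guarantees a rainbow copy of a bounded degree graph. Individual graphs can do better. Paths with $n-2$ edges always appear~\cite{Bo26}, and this does not follow from Theorem~\ref{thm:main}. It would be interesting to decide which bounded degree graphs with $n-3$, $n-2$ or $n-1$ edges always appear, as was done in~\cite{MP25} for trees in colourings by abelian groups.

The authors of~\cite{Ar26} also conjectured that $V(K_n)$ can always be partitioned into a bounded number of rainbow $r$-th powers of cycles. We note that this follows already from~\cite{EGJ}, with $r+1$ parts for large $n$. By~\cite[Theorem~1.3]{EGJ}, for fixed $\delta>0$ and large $m$, a properly edge-coloured $K_m$ contains a rainbow copy of a given bounded degree $m$-vertex graph $H$ if each colour appears at most $(1-\delta)\binom m2/e(H)$ times. Split $V(K_n)$ randomly into $r+1$ parts. With high probability, each colour appears at most $(1+o(1))m/(2r+2)$ times in a part of size $m$, which is enough when $e(H)=rm$. For large even $n$, $r$ parts do not suffice, since with $n-1$ colours each part has at most $(n-1)/r$ vertices.

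Some restriction on $H$ is needed in Theorem~\ref{thm:main}, because there are proper edge-colourings whose rainbow cliques have only $O((n\log n)^{1/3})$ vertices~\cite{Ba85}. We do not know how fast $\Delta$ may grow with $n$. In particular, our method does not settle the conjecture of Montgomery, Pokrovskiy and Sudakov for trees of unbounded degree.

\end{document}
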